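\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbW}{{\mathbb W}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\bbJ}{{\mathbb J}}
\newcommand{\rO}{{\mathrm O}}
\newcommand{\rU}{{\mathrm U}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\re}{{\mathrm{Re}\,}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fgl}{{\mathfrak{gl}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
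\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bF}{{\mathbf F}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\begin{document}

\title[Theta lifts of induced modules]{Local theta lifts of
cohomologically induced modules and standard modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the full and higher theta lifts from the smaller to the
larger member of a real dual pair of type I. We prove that they commute
with cohomological induction, under a positivity condition which
involves only the smaller group, and with parabolic induction in the
Langlands range. It follows that a standard module has no higher lifts
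and that its full lift is an explicit induced module. This computes the
Euler--Poincar\'e theta lift of every Harish-Chandra module. In the
stable range it gives the character of the full theta lift of every
irreducible module.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper describes the effect of cohomological induction and of real
parabolic induction on local theta lifts. These two functors produce all
the standard modules, so we also obtain a character formula for the
lifts of arbitrary Harish-Chandra modules. The modules need not be
unitarizable or tempered, and their infinitesimal characters may be
singular.

\smallskip

Let $(G,G')$ be one of the dual pairs
\[
(\rO(p,q),\Sp(2m,\bbR)),\quad (\Sp(p,q),\rO^*(2m)),\quad
(\rU(p,q),\rU(p',q')),
\]
taken in either order. The complexifications $G_\bbC$ and $G'_\bbC$ are
classical groups of matrices of sizes $n$ and $N$. We put
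$\epsilon=1,-1,0$ according as $G'_\bbC$ is orthogonal, symplectic or
general linear. Throughout the paper we assume that
\[
\ell:=N-n-\epsilon\geq 0.
\]
Exchanging $G$ and $G'$ changes the sign of $\ell$, so every pair
satisfies this condition in at least one order.

Let $K$ and $K'$ be maximal compact subgroups and let $\omega$ be the
Fock model of the oscillator representation. All modules of $G$ and $G'$
are genuine modules of the metaplectic covers, which we omit from the
notation. For a $(\fg,K)$-module $\pi$ we define the $(\fg',K')$-modules
\[
\Theta_i(\pi)=H_i(\fg,K;\omega\otimes\pi),\qquad
\Theta(\pi)=\Theta_0(\pi).
\]
If $\pi$ is irreducible, then $\Theta(\pi)$ is the full (or big) theta
lift of the contragredient $\pi^\vee$ in the sense of Howe \cite{H}, and
$\Theta_i(\pi)$ is a predual of
$\mathrm{Ext}^i_{\fg,K}(\omega,\pi^\vee)$.

Let $V$ and $V'$ be the standard modules of $G_\bbC$ and $G'_\bbC$. Let
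$\fq=\fl\oplus\fu$ be the stabilizer in $\fg$ of an isotropic subspace
$X$ of $V$ of dimension $k$, so that $\fl=\fgl(X)\oplus\fg_0$. Suppose
first that $\fq$ is $\theta$-stable. The Levi subgroup is then
$\rU(a,b)\times G_0$, with two factors $\rU(a_i,b_i)$ in place of
$\rU(a,b)$ if $G$ is unitary. An isotropic subspace $X'$ of $V'$
\emph{matches} $X$ if it is $\theta$-stable and has the same signature;
see Section \ref{S22}. Its stabilizer $\fq'$ has Levi subgroup
$\rU(a,b)\times G_0'$, and $(G_0,G_0')$ is a dual pair with the same
$\ell$. We denote by $\cL$ and $\cL'$ the functors of cohomological
induction from $\fq$ and $\fq'$ in the middle degree. They are
normalized so as to preserve infinitesimal characters, and they include
twists by characters of finite order which are specified in Section
\ref{S24}. Here is our first main result.

\begin{thm}\label{T11}
Let $\sigma$ and $\pi_0$ be irreducible modules of $\rU(a,b)$ and $G_0$.
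Let $(\lambda_1,\ldots,\lambda_k)$ be the infinitesimal character of
$\sigma$ in the coordinates of $\fgl(X^*)$, and let $(\mu_j)$ be that of
$\pi_0$. Suppose that
\begin{equation}\label{eq1}
\re\lambda_i\geq0\quad\text{and}\quad \re\lambda_i\geq|\re\mu_j|
\qquad\text{for all }i,j.
\end{equation}
\begin{enumerate}[(i)]
\item If no subspace of $V'$ matches $X$, then
$\Theta_i(\cL(\sigma\otimes\pi_0))=0$ for all $i$.
\item Otherwise, for all $i\geq 0$,
\[
\Theta_i(\cL(\sigma\otimes\pi_0))\simeq\cL'(\sigma\otimes\Theta_i(\pi_0)),
\]
and the modules cohomologically induced from
$\sigma\otimes\Theta_i(\pi_0)$ in the other degrees are zero.
\end{enumerate}
\end{thm}

If $G_\bbC$ is symplectic, or orthogonal with $G_0\neq1$, then
\eqref{eq1} is exactly the weakly good range for $G$. Nothing is assumed
about $G'$. The infinitesimal character of $\Theta_i(\pi_0)$ has the
additional coordinates $\frac{\ell-1}2,\frac{\ell-3}2,\ldots$, so the
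induction on the right hand side may be far from the weakly good range.

Now suppose that $\fq$ comes from a real parabolic subgroup with Levi
factor $\GL_j(D)\times G_0$, where $D=\bbR$, $\bbC$ or $\bbH$. In this
case $X'$ matches $X$ if it comes from a real isotropic subspace of the
same dimension. We write $\sigma\rtimes\pi_0$ and
$\sigma\rtimes'\pi_0'$ for normalized parabolic induction to $G$ and
$G'$, again with the twists of Section \ref{S24}.

\begin{thm}\label{T12}
Let $\sigma$ be an irreducible unitary representation of $\GL_1(D)$ or a
discrete series representation of $\GL_2(\bbR)$, multiplied by
$|\det|^\nu$ with $\nu\geq0$. Let $\pi_0$ be any module of $G_0$.
\begin{enumerate}[(i)]
\item If no subspace of $V'$ matches $X$, then
$\Theta_i(\sigma\rtimes\pi_0)=0$ for all $i$.
\item Otherwise
$\Theta_i(\sigma\rtimes\pi_0)\simeq\sigma\rtimes'\Theta_i(\pi_0)$ for
all $i\geq0$.
\end{enumerate}
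\end{thm}

We recall the earlier work. Li \cite{Li} showed that sufficiently
regular discrete series lift to modules $A_\fq(\lambda)$. For unitary
groups, Cossutta \cite{Co} treated further modules $A_\fq(\lambda)$, and
Ichino \cite{I1,I2} determined the small theta lifts of all tempered
representations. Loke, Ma and Tang \cite{LMT} studied the lifts of
characters and of unitary lowest weight modules of the symplectic group.
They showed that these are compatible with Zuckerman functors and are
subquotients of cohomologically induced modules; see also \cite{Ma}.
These results concern particular families of representations. Theorem
\ref{T11} is a general compatibility of this kind, for the lifting
functors themselves. In Section \ref{S54} we use its proof to show that
the whole induced module of \cite[Theorem 1.4]{LMT} is a theta lift.

Theorem \ref{T12} refines the induction principle of Kudla \cite{Ku},
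whose archimedean versions are in \cite{Mo,AB1,Pa}. That principle
provides a nonzero map from $\omega$ to a tensor product of induced
modules. Here we obtain isomorphisms in all degrees, including at the
points of reducibility.

\subsection{Standard modules and characters}\label{S13}
By a \emph{standard module} of $G$ we mean a module
\[
B=\sigma_1\rtimes\cdots\rtimes\sigma_t\rtimes
\cL(\chi_1\otimes\cL(\chi_2\otimes\cdots\cL(\chi_r\otimes\pi_{00})\cdots)).
\]
The $\sigma_i$ are as in Theorem \ref{T12}. The $\chi_j$ are characters
of $\rU(1)$, attached to $\theta$-stable isotropic lines, with
parameters $\lambda_1\geq\cdots\geq\lambda_r\geq0$. The last factor
$G_{00}$ is the trivial group or a real orthogonal group in one or two
variables, and $\pi_{00}$ is a character of finite order. We define the
module
\[
B'=\sigma_1\rtimes'\cdots\rtimes'\sigma_t\rtimes'
\cL'(\chi_1\otimes\cL'(\chi_2\otimes\cdots
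\cL'(\chi_r\otimes\Theta(\pi_{00}))\cdots))
\]
of $G'$, with $B'=0$ if at some step there is no matching subspace. If
$G_{00}$ is trivial, then $\Theta(\pi_{00})$ is one dimensional. If
$G_{00}=\rO(1)$, it is one half of an oscillator representation. The
groups in two variables are needed only for even orthogonal $G$, to
distinguish $\pi$ from $\pi\otimes\det$.

\begin{thm}\label{T14}
\begin{enumerate}[(i)]
\item For every standard module $B$ we have $\Theta(B)\simeq B'$ and
$\Theta_i(B)=0$ for $i>0$.
\item Let $\pi$ be a Harish-Chandra module of $G$. Its class in the
Grothendieck group can be written as $[\pi]=\sum_B m_B[B]$ with $B$
standard and $m_B\in\bbZ$. For any such expression,
\[
\sum_i(-1)^i[\Theta_i(\pi)]=\sum_B m_B[B'].
\]
\item If $(G,G')$ is in the stable range with $G$ the smaller member,
then $[\Theta(\pi)]=\sum_B m_B[B']$.
\end{enumerate}
\end{thm}

The integers $m_B$ and the composition factors of $B'$ are computed by
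the Kazhdan--Lusztig--Vogan algorithm \cite{V1} and its extensions to
metaplectic and disconnected groups \cite{RT,LV}. Thus (iii) gives all
the composition factors of every full theta lift in the stable range.
The $K'$-types and the associated cycles of these lifts were found by
Loke and Ma \cite{LM}, who also proved irreducibility for unitarizable
$\pi$, with one exception. Geng and Wu \cite{GW} recently proved for all
archimedean pairs that the small lift occurs once in the full lift.

The alternating sum in (ii) was introduced for $p$-adic groups by Adams,
Prasad and Savin \cite{APS}. For real groups it is well defined by
\cite{Ki}; see \cite{GX} for smooth representations. The higher terms
cannot be omitted. For example, let $G=\mathrm{SL}(2,\bbR)$ and
$G'=\rO(p,q)$ with $p+q\geq4$ even. Let
$0\to D^+\oplus D^-\to B\to F\to0$ be the Langlands presentation of a
finite dimensional module $F$. By (i) there is an exact sequence
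\[
0\to\Theta_1(F)\to\Theta(D^+)\oplus\Theta(D^-)\to B'\to\Theta(F)\to0,
\]
and $B'=0$ if $q=0$. Outside the stable range, Theorem \ref{T14} does
not separate the individual $\Theta_i(\pi)$ for a general irreducible
$\pi$. We also do not compare (ii) with the integral formula for
characters conjectured by Przebinda \cite{Pz}.

All three theorems rest on Proposition \ref{P31}, which expresses the
$\fu$-homology of the Weyl algebra as sheaf cohomology on the isotropic
Grassmannian of $V'$. Its proof uses Kempf's collapsing of homogeneous
bundles \cite{Ke} and a dimension count in the manner of Kraft and
Procesi \cite{KP}. The condition $\ell\geq0$ appears there as the
nonnegativity of a discrepancy. Theorem \ref{T12} is proved in Section
\ref{S4}, and Theorems \ref{T14} and \ref{T11} in Section \ref{S6}.

\section{The induction functors}\label{S2}

In this section we fix notation and give the precise definitions of the
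functors in Theorems \ref{T11} and \ref{T12}. A compact group and its
complexification are denoted by the same letter.

\subsection{Dual pairs}\label{S21}
Suppose first that $\epsilon=\pm1$. The complexified symplectic space is
$\bbW=V\otimes V'$. Let $A$ be its Weyl algebra. It contains $\fg$ and
$\fg'$ as spaces of symmetrized quadratic elements. The Cartan
involutions are given by operators $J$ on $V$ and $J'$ on $V'$, and
$\omega=A/A\bbL$, where $\bbL$ is one of the two eigenspaces of
$J\otimes J'$. We label the eigenspaces $V_\pm$ of $J$ and $V'_\pm$ of
$J'$ so that
\[
\bbL=V_+\otimes(V'_+)^\perp\oplus V_-\otimes(V'_-)^\perp .
\]

For unitary groups we use the same notation with the following
conventions. The space $V=V^1\oplus V^2$ is an orthogonal space, split
into isotropic subspaces of dimension $n$, and $G_\bbC=\GL(V^1)$.
Likewise $V'=V'^1\oplus V'^2$ is a symplectic space, split into
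isotropic subspaces of dimension $N$. All subspaces and linear maps are
graded, and $V\otimes V'$ means
$V^1\otimes V'^2\oplus V^2\otimes V'^1$. Thus $X=X^1\oplus X^2$ has a
pair of dimensions $(k_1,k_2)$, and $\GL(X)=\GL(X^1)\times\GL(X^2)$. A
formula containing $k$, $\det$ or $\tr$ is applied to each factor with
$k=k_i$, and the results are multiplied or added.

\subsection{Matching subspaces}\label{S22}
Write $V=X\oplus V_0\oplus X^*$ and $\fq=\fl\oplus\fu$ as in Section
\ref{S1}. Let $M=K_X\times K_0$ be the intersection of $K$ with the Levi
subgroup $L$. There are two cases.
\begin{itemize}
\item[(C)] $X=X_+\oplus X_-$ is $J$-stable and $X^*$ is its complex
conjugate. Then $K_X=\GL(X_+)\times\GL(X_-)$.
\item[(R)] $X$ is the complexification of a real isotropic subspace and
$X^*=JX$. Then $K_X$ is the isometry group of the form
$\beta_X=\langle J\cdot,\cdot\rangle$ on $X$.
\end{itemize}

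We have $\omega=\omega_1\otimes\omega_2$, where $\omega_1$ and
$\omega_2$ are the Fock models for $(X\oplus X^*)\otimes V'$ and
$V_0\otimes V'$. The elements of $X\otimes V'$ are the linear functions
on $\Hom(X,V')$, and $\omega_1$ is a $\mathcal D$-module on this space.
In case (C) it is the $\delta$-module of the subspace
\[
\Sigma=\Hom(X_+,V'_+)\oplus\Hom(X_-,V'_-).
\]
In case (R) it consists of the polynomials times $e^{-\beta}$. Here
$\beta(x)$ is a nonzero multiple of $\tr(\beta_X^{-1}x^*\beta')$, and
$\beta'=\langle J'\cdot,\cdot\rangle$.

Let $\cX$ be the variety of isotropic subspaces $X'\subset V'$ of
dimension $k$. It is nonempty and irreducible since $\ell\geq0$. In case
(C) we say that $X'$ matches $X$ if $X'=x(X)$ for some $x\in\Sigma$. In
case (R) we say so if $\beta'$ is nondegenerate on $X'$. By Witt's
theorem the matching subspaces form a single $K'$-orbit $S$, possibly
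empty. It is closed in case (C). In case (R) it is open, and it is
nonempty if and only if it contains a real point.

If $S\neq\emptyset$, we fix $y\in S$, real in case (R). It gives
$V'=X'\oplus V_0'\oplus X'^*$, a parabolic subalgebra
$\fq'=\fl'\oplus\fu'$ and a group $M'=K_{X'}\times K_0'$. We identify
$\GL(X)$ with $\GL(X')$ by an isomorphism $x_0\colon X\to X'$, which
lies in $\Sigma$ in case (C) and is a real isometry from $\beta_X$ to a
multiple of $\beta'$ in case (R). Let $\omega_0$ be the Fock model for
$(G_0,G_0')$. In case (C) we put
\[
s=\dim(\fu\cap\fk),\qquad s'=\dim(\fu'\cap\fk')=\dim S,\qquad
e=\dim(\fu'\cap\fp')=\mathrm{codim}\,S .
\]

For any $X'\in\cX$ we define the isotropic subspace
\[
\bbJ=X\otimes X'^\perp\oplus V_0\otimes X'\subset\bbW ,
\]
and we put $d=\dim(\bbJ\cap\bbL)$. Let $\cS_{X'}$ be the
$\mathcal D$-module on $\Hom(X,X')$ given by the $\delta$-module of
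$\Sigma\cap\Hom(X,X')$ in case (C), and by the polynomials times
$e^{-\beta}$ in case (R). We give it the geometric action of
$(\fgl(X),K_X)$, in which $\fgl(X)$ acts by vector fields. If $X'=y$, we
also give it the geometric action of $(\fgl(X'),K_{X'})$.

\begin{lemma}\label{L23}
\begin{enumerate}[(i)]
\item The homology $H_j(\bbJ,\omega)$ vanishes for $j\neq d$. The module
$H_d(\bbJ,\omega)$ is the tensor product of $\cS_{X'}$ and a module on
which $(\fgl(X),K_X)$ acts by a character $\zeta_X$ with differential
$\frac N2\tr$.
\item If $X'=y$, then $\fu'$ acts by zero, and as
$(\fl\oplus\fl',M\times M')$-modules
\[
H_d(\bbJ,\omega)\simeq\cS_y\otimes\omega_0\otimes\zeta
\]
for a character $\zeta=\zeta_X\zeta_0\zeta_{X'}\zeta_0'$ of the four
factors. On $\fgl(X)\oplus\fg_0\oplus\fg_0'$, with $\fgl(X)$ embedded
diagonally, its differential is $\rho(\fu)+\rho(\fu')$.
\item In case (C), $d=s+e$ for $X'=y$.
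\end{enumerate}
\end{lemma}

\begin{proof}
There is a symplectic basis such that $\bbJ$ and $\bbL$ are both spanned
by basis vectors. A calculation in one variable shows that the homology
lies in degree $d$, and that it is the simple module for the Weyl
algebra of $\bbJ^\perp/\bbJ$ generated by a vector killed by
$\bbL\cap\bbJ^\perp$. The two summands of $\bbJ$ act on $\omega_1$ and
$\omega_2$ respectively. The first consists of the linear functions
vanishing on $\Hom(X,X')$, so its homology is the derived restriction of
$\omega_1$ to that subspace. Since $\fgl(X)$ acts on $\omega_1$ by
vector fields plus $\frac N2\tr$, we get (i).

Let $X'=y$. Then $\fu'\subset\bbJ A$ and
\[
\bbJ^\perp/\bbJ=(X\otimes X'^*)\oplus(X^*\otimes X')\oplus(V_0\otimes V_0').
\]
The simple module above is $\cS_y\otimes\omega_0$. The two actions of
$(\fl\oplus\fl',M\times M')$ on it induce the same action on the Weyl
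algebra, so they differ by a character $\zeta$. Normal ordering shows
that $d\zeta$ is half the trace on $\bbJ\oplus(X\otimes X'^*)$.

Let $w_1\in X^*\otimes X'$ and $w_2\in X\otimes X'^*$ correspond to
$x_0$ and $x_0^{-1}$. The map
\[
\fu\oplus\fu'\to\bbJ,\qquad (Y,Y')\mapsto Yw_1+Y'w_2
\]
is bijective. Indeed it takes $X\otimes V_0\subset\fu$ and
$X'\otimes V_0'\subset\fu'$ onto $V_0\otimes X'$ and $X\otimes V_0'$,
and it takes the remaining summands onto the symmetric and the skew
parts of $X\otimes X'$. It commutes with
$\fgl(X)\oplus\fg_0\oplus\fg_0'$, which gives the formula for $d\zeta$.
In case (C), $w_1$ lies in $\bbL$ and $w_2$ lies in the other
eigenspace of $J\otimes J'$. The two eigenspaces are preserved by
$\fk,\fk'$ and exchanged by $\fp,\fp'$. Hence
$\bbJ\cap\bbL\simeq(\fu\cap\fk)\oplus(\fu'\cap\fp')$, which is (iii).
\end{proof}

In case (R), $\zeta$ is the usual character of the mixed model. In case
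(C), it can be read off from the generator of $H_d(\bbJ,\omega)$, which
spans the product of $\wedge^d(\bbJ\cap\bbL)$ and the vacuum line. When
$S=\emptyset$, the choice of $\zeta_0$ below is immaterial, and we take
any character with differential $\rho(\fu)$ which converts genuine
modules for the cover in use to genuine modules for the cover of $G_0$
induced from $G$.

\subsection{Definition of the functors}\label{S24}
We put $\tau=\sigma\otimes\det^{(\ell+k)/2}$ in case (C) and
$\tau=\sigma\otimes|\det|^{(\ell+k)/2}$ in case (R). In case (C),
$\sigma$ is a module of the cover of $\rU(a,b)$ for which $\tau$ is a
$(\fgl(X),K_X)$-module. Given modules $\pi_0$ and $\pi_0'$ of $G_0$ and
$G_0'$, let
\[
Z=\tau\zeta_X^{-1}\otimes\pi_0\zeta_0^{-1},\qquad
Z'=\tau\zeta_{X'}\otimes\pi_0'\zeta_0' .
\]
The group $\GL(X)$ acts on $\wedge^{\rm top}\fu$ by
$\det^{n-k+\epsilon}$. By Lemma \ref{L23}, as modules of the Lie
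algebras, $Z$ is $\sigma\otimes\pi_0$ shifted by $-\rho(\fu)$, and $Z'$
is $\sigma\otimes\pi_0'$ shifted by $\rho(\fu')$.

Let $\Pi_j$ and $\Pi_j'$ be the derived Bernstein functors from $M$ to
$K$ and from $M'$ to $K'$. In case (C) we define
\begin{align*}
\cL_j(\sigma\otimes\pi_0)&=\Pi_j(U(\fg)\otimes_\fq Z),\\
\cL'_j(\sigma\otimes\pi_0')&=\Pi'_j\big(U(\fg')\otimes_{\fq'}
(Z'\otimes\wedge^{\rm top}(\fg'/\fq'))\big),
\end{align*}
and we put $\cL=\cL_s$, $\cL'=\cL'_{s'}$. Our $\fq$ is the
$\overline{\fq}$ of \cite{KV}. Condition \eqref{eq1} implies that
$\sigma\otimes\pi_0$ is in the weakly good range, so that
$\cL_j(\sigma\otimes\pi_0)=0$ for $j\neq s$ \cite[Theorem 5.99]{KV}.

In case (R) we define $\sigma\rtimes\pi_0=\Pi_0(U(\fg)\otimes_\fq Z)$.
The higher $\Pi_j$ vanish since $\fg=\fk+\fq$. We let
$\sigma\rtimes'\pi_0'$ be the module obtained from $Z'$ by unnormalized
parabolic induction. Both are the usual normalized induced modules, up
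to a twist of the inducing data by a character of finite order
\cite[XI.2]{KV}.

In both cases we put
\[
T_j=H_j(\fq,M;\omega\otimes Z).
\]
The Mackey isomorphism and Shapiro's lemma \cite[Chapter II]{KV} give a
spectral sequence $\Theta_i(\Pi_j(U(\fg)\otimes_\fq Z))\Rightarrow
T_{i+j}$ of $(\fg',K')$-modules. Therefore
\begin{equation}\label{eq2}
\Theta_i(\sigma\rtimes\pi_0)=T_i,\qquad
\Theta_i(\cL(\sigma\otimes\pi_0))=T_{s+i}\qquad(i\in\bbZ),
\end{equation}
the second provided that $\cL_j(\sigma\otimes\pi_0)=0$ for $j\neq s$.

\section{Localization on the isotropic Grassmannian}\label{S3}

Our aim here is to express $T_j$ as the hypercohomology of a complex of
sheaves on $\cX$.

The subspaces $\bbJ$ form a subbundle of $\cO_\cX\otimes\bbW$. We define
sheaves of right $A$-modules
\[
\cA=(\cO_\cX\otimes A)/\bbJ(\cO_\cX\otimes A),\qquad
\cA_m=\cA\otimes(\det X^{-1}\otimes\det X')^{m},
\]
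where $X'$ now denotes the tautological bundle. They are equivariant for
$L_\bbC\times G'_\bbC$, which acts on $A$ by conjugation. The Weyl
algebra of $\bbJ^\perp/\bbJ$ acts fibrewise on the left. It contains the
differential operators on $\Hom(X,X')$. In particular, left
multiplication by the determinant of $x\in\Hom(X,X')$ and by the
determinant of the partial derivatives gives equivariant maps
\[
\det x\colon\cA_m\to\cA_{m+1},\qquad
\det\partial\colon\cA_{m+1}\to\cA_m .
\]
At every point of $\cX$ we have $\fu\subset\bbJ A$. Hence
$a\mapsto(\det x)^ma$ defines a map $A/\fu A\to\Gamma(\cX,\cA_m)$.

\begin{prop}\label{P31}
We have $H_j(\fu,A)=0$ for $j>0$. For $m=0$ and $m=\ell$, the map
$A/\fu A\to\Gamma(\cX,\cA_m)$ is bijective and $H^j(\cX,\cA_m)=0$ for
$j>0$.
\end{prop}

\begin{proof}
We filter $A$ by degree. The filtration is exhaustive and bounded below,
so it suffices to prove the associated graded statements.

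A point of $\bbW^*$ is a triple of linear maps $x\colon X\to V'$,
$w\colon V_0\to V'$ and $\xi\colon X^*\to V'$. Let $\cZ\subset\bbW^*$ be
the subscheme defined by the symbols of $\fu$. Its equations say that
$x(X)$ is isotropic and orthogonal to $w(V_0)$. On the open set
$\cZ^\circ$ where $x$ is injective, their differentials are independent.
If $\epsilon=\pm1$, the locus in $\cZ$ where $x$ has rank $r$ has
dimension
\[
\delta(r)=r(N-r)-\tfrac12r(r+\epsilon)+kr+(n-2k)(N-r)+kN,
\]
and for $1\leq r\leq k$
\[
\delta(r)-\delta(r-1)=\ell+3(k-r)+\tfrac12(3+\epsilon)>0 .
\]
In the unitary case the locus of ranks $(r_1,r_2)$ has dimension
\[
\sum_{i=1,2}\big(r_i(N-r_i)+k_ir_i+(n-k_1-k_2)(N-r_i)+k_iN\big)-r_1r_2 .
\]
This exceeds the dimension for $(r_1-1,r_2)$ by
$\ell+1+2(k_1-r_1)+(k_2-r_2)>0$, and similarly for $r_2$. Hence in all
cases $\cZ$ is a complete intersection in which $\cZ^\circ$ is dense. So
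it is reduced and Gorenstein, and its dualizing sheaf $\Omega_\cZ$ is
generated by the residue form $\eta$. The Koszul complex shows that
$H_j(\fu,A)=0$ for $j>0$ and that $\mathrm{gr}(A/\fu A)=\cO(\cZ)$.

Let $E\to\cX$ be the vector bundle
\[
E=\{(X',x,w,\xi):x(X)\subset X',\ w(V_0)\subset X'^\perp\},
\]
and let $\Delta\subset E$ be the divisor $\det x=0$. Then
$\mathrm{gr}\,\cA_m$ is the direct image of $\cO_E(m\Delta)$ on $\cX$.
The projection $f\colon E\to\cZ$ is projective and maps
$E\setminus\Delta$ isomorphically onto $\cZ^\circ$. As $\cZ$ is affine,
we have to show that $Rf_*\cO_E(m\Delta)=\cO_\cZ$ for $m=0$ and
$m=\ell$.

Let $\GL(X)$ act on the variable $x$ alone. The form $\eta$ transforms
by $\det^{N-(n-k+\epsilon)}=\det^{\ell+k}$. Over an open subset of $\cX$
on which $E$ is trivial, a generator $\eta_0$ of the canonical sheaf
$\Omega_E$ transforms by $\det^k$. Hence $f^*\eta/((\det x)^\ell\eta_0)$
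is a $\GL(X)$-invariant unit on the complement of $\Delta$. It is
independent of $x$, so it is a unit everywhere. We conclude that
$f^*\eta$ has divisor $\ell\Delta$.

Since $\ell\geq0$, pullback defines a map $\Omega_\cZ\to f_*\Omega_E$.
Its composite with the trace map $f_*\Omega_E\to\Omega_\cZ$ is the
identity on $\cZ^\circ$, hence on $\cZ$. The trace map is injective
because $f_*\Omega_E$ is torsion free. So both maps are isomorphisms. By
the Grauert--Riemenschneider theorem, $Rf_*\Omega_E=\Omega_\cZ$. This is
the case $m=\ell$. Grothendieck duality then gives
$Rf_*\cO_E=R\mathcal{H}om(Rf_*\Omega_E,\Omega_\cZ)=\cO_\cZ$, which is
the case $m=0$.
\end{proof}

\subsection{}\label{S32}
Let $\cN$ be an $L_\bbC\times G'_\bbC$-equivariant right $A$-module, or
a sheaf of such modules. Let
$\bT(\cN)=\cN\otimes\wedge^\bullet\bbW\otimes\omega$ be the Koszul
complex, in which $w\in\bbW$ acts by
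$u\otimes v\mapsto uw\otimes v-u\otimes wv$. It computes
$\mathrm{Tor}^A(\cN,\omega)$. The diagonal action makes it a complex of
$(\fl\oplus\fg',M\times K')$-modules. Inner derivations act trivially on
$\mathrm{Tor}$. So for $\cN=A/\bbJ A$ the resulting action of
$\fl\oplus\fq'$ on homology is the one given by left multiplication.
Finally let
\[
\bF(\cN)=C_\bullet(\fl,M;\bT(\cN)\otimes Z)
\]
be the total complex of relative Lie algebra homology.

By Proposition \ref{P31}, $\wedge^\bullet\fu\otimes A$ is a resolution
of $A/\fu A$. Hence there are equivariant quasi-isomorphisms
\[
\wedge^\bullet\fu\otimes\omega\longleftarrow
\bT(\wedge^\bullet\fu\otimes A)\longrightarrow\bT(A/\fu A),
\]
and the homology of $\bF(A/\fu A)$ is $T_\bullet$. The rest of
Proposition \ref{P31} now gives isomorphisms of $(\fg',K')$-modules
\begin{equation}\label{eq3}
T_j\simeq\bbH^{-j}(\cX,\bF(\cA_m))\qquad\text{for }m=0\text{ and }m=\ell.
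\end{equation}

By an \emph{equivariant sheaf} we mean a quasi-coherent
$\cO_\cX$-module with compatible actions of $\fg'$ and $K'$. Then
$\bF(\cA_m)$ is a bounded complex of flat equivariant sheaves. The fibre
of $\bT(\cA)$ at $X'$ has homology $H_\bullet(\bbJ,\omega)$.

\begin{lemma}\label{L33}
Let $\cF$ be a bounded complex of flat equivariant sheaves whose fibres
are exact outside $S$. If $S=\emptyset$, then $\cF$ is exact. Otherwise
let $W_b$ be the $b$-th homology of its fibre at $y$, and suppose that
$\fu'$ acts by zero on $W_b$.
\begin{enumerate}[(i)]
\item In case (R), $\bbH^{-b}(\cX,\cF)$ is obtained from $W_b$ by
unnormalized parabolic induction.
\item In case (C), there is a spectral sequence of $(\fg',K')$-modules
\[
\Pi'_{s'-a}\big(U(\fg')\otimes_{\fq'}(W_b\otimes\wedge^{\rm top}(\fg'/\fq'))\big)
\Rightarrow\bbH^{a+e-b}(\cX,\cF),\qquad a\geq0 .
\]
\end{enumerate}
\end{lemma}

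\begin{proof}
There are finitely many $K'$-orbits on $\cX$. Let $S_1\neq S$ be one of
them. The restriction of $\cF$ to $S_1$ is a complex of homogeneous
bundles with an exact fibre, so it is exact. The local cohomology of
$\cO_\cX$ along $S_1$ is filtered by vector bundles on $S_1$. Hence the
local cohomology of $\cF$ along $S_1$ is zero. This settles the case
$S=\emptyset$.

In case (R) we get $\bbH(\cX,\cF)=\bbH(S,\cF)$, and $S=K'/M'$ is affine.
The sections over $S$ of each term form the $K'$-module induced from its
fibre. Evaluation at $y$ is a $(\fq',M')$-map. Frobenius reciprocity
gives a $(\fg',K')$-map to the parabolically induced module. It is
bijective since $\fg'=\fk'+\fq'$, and (i) follows because parabolic
induction is exact.

In case (C) the homology sheaves of $\cF$ are supported on $S$. On the
big cell around $y$, the opposite nilradical makes any equivariant sheaf
into a $\mathcal D$-module, so Kashiwara's lemma applies. It shows that
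an equivariant sheaf $\cH$ supported on $S$ has its derived fibre $W$ at
$y$ in the single homological degree $e$. It also shows that the local
cohomology of $\cH$ at $y$ lies in degree $s'$ and equals
\[
P=U(\fg')\otimes_{\fq'}(W\otimes\wedge^{\rm top}(\fg'/\fq')).
\]
Thus the homology sheaf of $\cF$ in degree $b-e$ has $W=W_b$. The
duality theorem of \cite{HMSW}, extended to arbitrary inducing modules
by Oshima \cite{O}, states that $H^a(\cX,\cH)\simeq\Pi'_{s'-a}(P)$. Now
(ii) is the hypercohomology spectral sequence.

We recall why the duality theorem holds in this form. The variety
$K'/M'$ is affine, and the fibres of $K'/M'\to S$ are affine spaces of
dimension $s'$. Take the local cohomology of $\cO_{K'/M'}\boxtimes\cH$
along the graph of this map, and form its de Rham complex along $K'/M'$.
The global sections give the standard complex for the Zuckerman functors
$\Gamma^\bullet(P)$, shifted by $s'$. By the Poincar\'e lemma on the
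fibres, the direct image on $\cX$ is $\cH[-2s']$. Hence
$H^a(\cX,\cH)=\Gamma^{s'+a}(P)$, which is $\Pi'_{s'-a}(P)$ by
\cite[Theorem 3.5]{KV}.
\end{proof}

\section{Proof of Theorem \ref{T12}}\label{S4}

In this section we are in case (R), and $\sigma$ is as in Theorem
\ref{T12}.

\begin{lemma}\label{L41}
The homology $H_j(\fgl(X),K_X;\cS_{X'}\otimes\tau)$ is zero unless $j=0$
and $X'\in S$. For $j=0$ and $X'=y$, it is isomorphic to $\tau$ as a
$(\fgl(X'),K_{X'})$-module.
\end{lemma}

\begin{proof}
We begin with a remark. On a $\mathcal D$-module on $\Hom(X,X')$, the
centres of $U(\fgl(X))$ and $U(\fgl(X'))$ act by the same operators, up
to the antipode. By Wigner's lemma, the homology therefore has the
infinitesimal character of $\tau$.

\smallskip\noindent\underline{Case 1.} The group is $\GL_1(D)$. Then
$K_X$ is $\rO(1)$, $\GL(1)$ or $\mathrm{SL}(2)$. The polynomials on
$\Hom(X,X')$ decompose as $\bbC[r]\otimes\mathrm{Harm}$, where $r$ is
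the invariant quadratic form and the space $\mathrm{Harm}$ of harmonics
is the regular representation of $K_X$. We have $\beta=br$, with
$b\neq0$ if and only if $X'\in S$. The identity element of $\fgl(X)$
spans a complement to the Lie algebra of $K_X$, and it acts on $\tau$ by
a scalar $t$ with $\re t>0$. The homology consists of its kernel and
cokernel on $(\cS_{X'}\otimes\tau)^{K_X}$. For a homogeneous element
$h\in(\mathrm{Harm}\otimes\tau)^{K_X}$ it acts by
\[
r^jhe^{-\beta}\mapsto\big((2j+\deg h+t)r^j-2br^{j+1}\big)he^{-\beta}.
\]
If $b=0$, this map is bijective. If $b\neq0$, it is injective with
cokernel $(\mathrm{Harm}\otimes\tau)^{K_X}$. This is $\tau$ as a
$K_{X'}$-module, and the centre acts correctly by the remark.

\smallskip\noindent\underline{Case 2.} The group is $\GL_2(\bbR)$.
Choose a basis $e_1,e_2$ of $X$ consisting of isotropic vectors for
$\beta_X$, and let $\fb$ be spanned by the matrix units
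$E_{11},E_{22},E_{12}$. The module $\tau$ is induced from $\SO(2)$ to
$\rO(2)$ from a Verma module $U(\fgl_2)\otimes_\fb\bbC_{(a_1,a_2)}$.
Here $a_2-a_1=m+1$ with $m\geq1$, and $\re(a_1+a_2)\geq\ell+2$. In
particular $\re a_2>1$. We have to compute
\[
H_\bullet(\fb,\SO(2);\cS_{X'}\otimes\bbC_{(a_1,a_2)}).
\]
Put $u=x(e_1)$ and $v=x(e_2)$. After scaling, $\beta(x)=\beta'(u,v)$,
and
\[
E_{11}=u\cdot\partial_u,\qquad E_{22}=v\cdot\partial_v,\qquad
E_{12}=u\cdot\partial_v .
\]

Suppose that $\beta'$ is degenerate on $X'$. We choose coordinates so
that $\beta'(u,v)=bu_1v_1$ with $b\in\{0,1\}$, and we write
$\xi_i=\partial/\partial v_i$. The operators $\xi_2$ and $\xi_1+bu_1$
are locally nilpotent on $\cS_{X'}$. The localization
$\cS_{X'}[\xi_1^{-1}]$ is zero if $b=0$. If $b=1$, then
$E_{12}=u_1\xi_1+u_2\xi_2$ acts on it as $-\xi_1^2$ plus a commuting
locally nilpotent operator, so it acts bijectively. In either case the
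localization has no homology. On the kernel and the cokernel of
$\cS_{X'}\to\cS_{X'}[\xi_1^{-1}]$, both $\xi_1$ and $\xi_2$ are locally
nilpotent. Hence $E_{22}$ acts locally finitely on them, with
eigenvalues in $\bbZ_{\geq0}$. Its eigenvalues on their
$E_{12}$-homology, tensored with $\bbC_{(a_1,a_2)}$, lie in
$a_2-1+\bbZ_{\geq0}$ and are not zero. So these two modules have no
homology either, and the same follows for $\cS_{X'}$.

Suppose now that $\beta'(u,v)=u_1v_2+u_2v_1$. We filter $\cS_{X'}$ by
degree. The symbols of $E_{12}$ and $E_{11}+E_{22}$ are nonzero
multiples of $u_1u_2$ and $u_1v_2+u_2v_1$. These form a regular
sequence, so the higher homology vanishes. The associated graded of
$H_0$ is the part of
\[
\bbC[u,v]/(u_1u_2,\ u_1v_2+u_2v_1)
\]
on which $\deg_u-\deg_v=m+1$. In this ring $u_1^2v_2=u_2^2v_1=0$, so
that part has the basis $u_i^{j+m+1}v_i^j$ with $i=1,2$ and $j\geq0$.
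Thus the $\SO(2)$-types of $H_0$ are $\pm(m+1+2j)$, each occurring once.
Together with the infinitesimal character, this identifies $H_0$ with
$\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T12}]
We take $m=0$ in \eqref{eq3}. By Lemma \ref{L23}, Lemma \ref{L41} and
the K\"unneth formula, the fibres of $\bF(\cA)$ are exact outside $S$.
At $y$ we have $d=0$, and the $b$-th homology of the fibre is
$\tau\zeta_{X'}\otimes\Theta_b(\pi_0)\zeta_0'$. The theorem follows from
Lemma \ref{L33} and \eqref{eq2}.
\end{proof}

\section{Cohomologically induced modules}\label{S5}

We turn to case (C). In this section $\pi_0$ is arbitrary, and $\sigma$
has an infinitesimal character which satisfies the following weakening
of \eqref{eq1}:
\begin{equation}\label{eq4}
\lambda_i+\tfrac{\ell+1}2\notin\bbZ_{\leq0}\qquad\text{for all }i .
\end{equation}

\begin{lemma}\label{L51}
For $m\geq\ell$, the map $\det x\colon\bF(\cA_m)\to\bF(\cA_{m+1})$ is a
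quasi-isomorphism.
\end{lemma}

\begin{proof}
By the Capelli identity \cite{HU}, the operators $\det\partial\,\det x$
and $\det x\,\det\partial$ on $\Hom(X,X')$ are the images of central
elements of $U(\fgl(X))$ under the geometric action. On the
infinitesimal character $(\eta_i)$, in the coordinates of $\fgl(X)$,
these central elements take the values
\[
\prod_i\big(\eta_i+\tfrac{k+1}2\big)\qquad\text{and}\qquad
\prod_i\big(\eta_i+\tfrac{k-1}2\big)
\]
respectively. Let $\cH$ be a homology sheaf of $\bT(\cA_m)$. Then
$\fgl(X)$ acts on $\cH\otimes Z$ by the geometric action tensored with
$\det^{-m}\otimes\tau$. By Wigner's lemma, the centre of the geometric
action acts on $H_\bullet(\fl,M;\cH\otimes Z)$ through
\[
\eta_i=\lambda_i+m-\tfrac{\ell+k}2 .
\]
Hence $\det\partial\,\det x$ acts there by the scalar
\[
\prod_i\big(\lambda_i+\tfrac{\ell+1}2+m-\ell\big).
\]
Replacing $m$ by $m+1$, we find that $\det x\,\det\partial$ acts by the
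same scalar on the corresponding groups for $\cA_{m+1}$. The scalar is
nonzero by \eqref{eq4}. These groups are the terms of spectral sequences
which converge to the homology of $\bF(\cA_m)$ and $\bF(\cA_{m+1})$. So
both composites of $\det x$ and $\det\partial$ are quasi-isomorphisms,
and the lemma follows.
\end{proof}

\begin{prop}\label{P52}
Suppose that \eqref{eq4} holds and that $\cL_j(\sigma\otimes\pi_0)=0$
for $j\neq s$. If $S=\emptyset$, then
$\Theta_i(\cL(\sigma\otimes\pi_0))=0$ for all $i$. Otherwise there is a
spectral sequence
\[
\cL'_{s'-a}(\sigma\otimes\Theta_b(\pi_0))\Rightarrow
\Theta_{b-a}(\cL(\sigma\otimes\pi_0)),\qquad a,b\geq0 .
\]
\end{prop}

\begin{proof}
Let $\cA_\infty$ be the direct limit of the $\cA_m$ under $\det x$. By
\eqref{eq3} with $m=\ell$ and Lemma \ref{L51}, we have
$T_j=\bbH^{-j}(\cX,\bF(\cA_\infty))$. The fibre of $\bT(\cA_\infty)$ at
$X'$ is described by Lemma \ref{L23}, with $\cS_{X'}$ replaced by its
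localization $\cS_{X'}[(\det x)^{-1}]$. If $X'\notin S$, then
$\Sigma\cap\Hom(X,X')$ contains no isomorphism, so this localization is
zero.

At $y$ we use $x_0$ to identify the set of isomorphisms with $\GL(X)$.
The localization becomes the $\delta$-module of the subgroup $K_X$. Let
$\fk_X$ be the Lie algebra of $K_X$. Since $K_X$ acts trivially on
$\wedge^{\rm top}(\fgl(X)/\fk_X)$, this $\delta$-module is
$U(\fgl(X))\otimes_{\fk_X}\cO(K_X)$, the Hecke algebra of the pair
$(\fgl(X),K_X)$ \cite[Chapter I]{KV}. Its homology with coefficients in
$\tau$ is $\tau$, in degree zero. Thus the fibre of $\bF(\cA_\infty)$ at
$y$ has homology
\[
W_{d+b}=\tau\zeta_{X'}\otimes\Theta_b(\pi_0)\zeta_0' .
\]
By Lemma \ref{L33}, $\cL'_{s'-a}(\sigma\otimes\Theta_b(\pi_0))$
contributes to $T_{d-e+b-a}$. We have $d-e=s$ by Lemma \ref{L23}(iii),
so the proposition follows from \eqref{eq2}.
\end{proof}

\begin{cor}\label{C53}
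Suppose in addition that $S\neq\emptyset$ and $\Theta_b(\pi_0)=0$ for
$b>0$. Then
$\Theta(\cL(\sigma\otimes\pi_0))\simeq\cL'(\sigma\otimes\Theta(\pi_0))$
and the higher lifts vanish. Moreover
$\cL'_j(\sigma\otimes\Theta(\pi_0))=0$ for $j\neq s'$.
\end{cor}

\begin{proof}
The spectral sequence gives
$\Theta_i(\cL(\sigma\otimes\pi_0))=\cL'_{s'+i}(\sigma\otimes\Theta(\pi_0))$
for all $i\in\bbZ$. The left hand side is zero for $i<0$ and the right
hand side is zero for $i>0$.
\end{proof}

\subsection{Lowest weight modules}\label{S54}
In this paragraph only, we adopt the notation of
\cite[Theorem 1.4]{LMT}. The group $G$ is symplectic of rank $p$, and
$G'=\rO(n,r)$ with $n\geq2p$. We assume that $n+r>2p$. The unitary
lowest weight module $L(\mu)$ has lowest $K$-type
$\mu+\frac{r'}2\mathbf 1_p$, and $n+r+r'>4p$. Its contragredient is a
quotient of a generalized Verma module $\cL_0(\sigma)$. Here $X$ is one
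of $V_\pm$, we have $s=0$, and $\lambda_i=\mu_i+\frac{r'}2-i$. Since
\[
\lambda_i+\tfrac{\ell+1}2\geq\tfrac12(n+r+r'-4p)>0,
\]
Corollary \ref{C53} applies. It shows that $\Theta(\cL_0(\sigma))$ is
cohomologically induced from $\rU(p)\times\rO(n-2p,r)$. Up to the
normalizing character, this is the module $A(\lambda)$ of \cite{LMT}.
The full lift of $L(\mu)$ is therefore a quotient of $A(\lambda)$, and
the kernel is the image of the lift of the maximal submodule of
$\cL_0(\sigma)$.

\section{Proofs of Theorems \ref{T14} and \ref{T11}}\label{S6}

\begin{proof}[Proof of Theorem \ref{T14}(i)]
We first check that $\Theta_i(\pi_{00})=0$ for $i>0$. This is clear if
$G_{00}$ is compact. If $G_{00}=\rO(1,1)$, then its partner is not
trivial because $\ell\geq0$. The generator of the Lie algebra of
$G_{00}$ raises the degree on the Fock space and has nonzero symbol. So
it is injective on $\omega\otimes\pi_{00}$, and
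$\Theta_1(\pi_{00})=0$.

The infinitesimal character of $\pi_{00}$ is zero, so each $\cL$ in the
definition of $B$ satisfies \eqref{eq1}. We apply Proposition \ref{P52}
and Corollary \ref{C53} to $\chi_r,\ldots,\chi_1$ in turn, and then
Theorem \ref{T12} to $\sigma_t,\ldots,\sigma_1$.
\end{proof}

We call a standard module \emph{basic} if $G_{00}$ is trivial or
$\rO(1)$.

\begin{lemma}\label{L61}
\begin{enumerate}[(i)]
\item If $\pi$ is irreducible, then $\Theta_i(\pi)$ has finite length.
Each of its composition factors occurs in $B'$ for some basic $B$ with
the same infinitesimal character as $\pi$.
\item The standard modules span the Grothendieck group of Harish-Chandra
modules of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Langlands classification, $\pi$ is the quotient of a module $I$
induced from a tempered representation with a positive exponent. The
other composition factors of $I$ have the same infinitesimal character
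and strictly shorter exponents \cite[IV.4]{BW}. A tempered
representation is a summand of a module induced from discrete series, so
$I$ is a direct summand of a basic standard module. Part (i) follows by
induction on the length of the exponent, using Theorem \ref{T14}(i) and
the long exact sequence for $\Theta_\bullet$.

The modules $I$ span the Grothendieck group. For (ii) it is therefore
enough to show that every irreducible tempered representation $\varpi$
of a group such as $G$ is a standard module. By \cite{KZ}, and
\cite{AB2} for the metaplectic group, $\varpi$ is unitarily induced from
a limit of discrete series. This proves the assertion unless
$G=\rO(p,q)$ with $p+q$ even.

In that case let $\varpi^+$ be a constituent of the restriction of
$\varpi$ to $\SO(p,q)$. It is a standard module for $\SO(p,q)$. If
$\varpi$ is induced from $\varpi^+$, then it is basic. Otherwise
$\varpi^+$ is fixed by $\rO(p,q)$, so its infinitesimal character has a
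zero coordinate. A discrete series of $\GL_2(\bbR)$ has no zero
coordinate. Hence this coordinate belongs to a factor $\rU(1)=\SO(2)$ or
$\GL_1(\bbR)=\SO(1,1)$, and the character of that factor extends to
$\rO(2)$ or $\rO(1,1)$. We take this group as $G_{00}$ and obtain a
standard module whose restriction is $\varpi^+$. For $\rO(1,1)$ we use
here that the real and the cohomological constructions of the
fundamental series agree \cite[Chapter XI]{KV}. The standard module is
then $\varpi$ or $\varpi\otimes\det$, and twisting $\pi_{00}$ by $\det$
exchanges the two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T14}(ii) and (iii)]
By Lemma \ref{L61}(i), $\sum_i(-1)^i\Theta_i$ is a well defined
homomorphism of Grothendieck groups. So (ii) follows from Theorem
\ref{T14}(i) and Lemma \ref{L61}(ii). In the stable range, $\omega$ is a
direct sum of $(\fg,K)$-modules $U(\fg)\otimes_\fk E$ with $E$ a finite
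dimensional $K$-module; see the proof of \cite[Proposition 2.1]{LM}.
These are projective, so $\Theta_i=0$ for $i>0$. This gives (iii).
\end{proof}

It remains to prove that the spectral sequence of Proposition \ref{P52}
degenerates under \eqref{eq1}. We adapt Vogan's argument for weakly
unipotent modules \cite{V2}. For an infinitesimal character $\eta$ and
$t>0$, let $c_t(\eta)$ be the number of coordinates with
$|\re\eta_j|\geq t$. Let $\rho^0=(\frac{\ell-1}2,\frac{\ell-3}2,\ldots)$
be the infinitesimal character of $\Theta(\pi_{00})$ for the basic
standard modules.

\begin{lemma}\label{L62}
Let $\pi_0$ be irreducible with infinitesimal character $\mu$, and let
$E$ be a composition factor of $\Theta_b(\pi_0)$.
\begin{enumerate}[(i)]
\item The infinitesimal character $\eta$ of $E$ satisfies
$c_t(\eta)=c_t(\mu)+c_t(\rho^0)$.
\item If $F$ is a finite dimensional algebraic representation of
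$G'_{0,\bbC}$, then every infinitesimal character $\eta$ which occurs in
$F\otimes E$ satisfies $c_t(\eta)\geq c_t(\rho^0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L61}(i) we may replace $E$ by $B'$, where $B$ is basic.
Then (i) is clear, since our functors preserve infinitesimal characters.

For (ii) we use the tensor identity at each step of the induction, and
we filter $F$ by modules of the Levi subgroup. We find that $\eta$
contains among its coordinates an infinitesimal character $\eta^0$ which
occurs in $F_0\otimes\Theta(\pi_{00})$, for some finite dimensional
algebraic $F_0$. The coordinates of $\eta^0$ are congruent to those of
$\rho^0$ modulo $\bbZ$. Moreover $\eta^0$ is regular for its integral
root system. This is clear if $\Theta(\pi_{00})$ is one dimensional. It
also holds for a half of an oscillator representation, whose
$\tau$-invariant contains all the simple integral roots. Hence the
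coordinates of $\eta^0$ are distinct in the unitary case. In the other
cases they have distinct absolute values, and they are nonzero if
$G'_\bbC$ is symplectic. Among such tuples, $\rho^0$ minimizes every
$c_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T11}]
Condition \eqref{eq1} implies the hypotheses of Proposition \ref{P52}.
This gives (i). For (ii) it suffices to show that
$\cL'_j(\sigma\otimes E)=0$ for $j\neq s'$, where $E$ is a composition
factor of some $\Theta_b(\pi_0)$.

Let $P=U(\fg')\otimes_{\fq'}W$ be the generalized Verma module in the
definition of $\cL'_j(\sigma\otimes E)$. Let $P^\dagger$ be the module
produced from $W$ with respect to the opposite parabolic subalgebra.
Both are graded by the identity element of $\fgl(X'^*)$, with $W$ in the
lowest degree. We claim that the natural map $P\to P^\dagger$ is
injective.

If not, the lowest graded piece of its kernel is killed by $\fu'$ and
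lies above $W$. Choose an infinitesimal character of $\fl'$ which occurs
in this piece. In our normalization write it as
$(\widetilde\lambda,\eta)$, with $\widetilde\lambda$ in the coordinates
of $\fgl(X'^*)$. Then
\begin{equation}\label{eq5}
\sum_i\re\widetilde\lambda_i>\sum_i\re\lambda_i ,
\end{equation}
and $\eta$ occurs in $F\otimes E$ for some finite dimensional algebraic
$F$. The piece is killed by $\fu'$, so $(\widetilde\lambda,\eta)$ is
conjugate to the infinitesimal character of $P$. By Lemma \ref{L62},
\[
c_t(\widetilde\lambda)+c_t(\rho^0)\leq c_t(\widetilde\lambda)+c_t(\eta)
=c_t(\lambda)+c_t(\mu)+c_t(\rho^0)
\]
for all $t>0$. If $t>\min_i\re\lambda_i$, then $c_t(\mu)=0$ by
\eqref{eq1}, so $c_t(\widetilde\lambda)\leq c_t(\lambda)$. For the other
$t$ the same inequality holds trivially, since all the coordinates of
$\lambda$ are counted. Integrating over $t$ gives
$\sum_i|\re\widetilde\lambda_i|\leq\sum_i\re\lambda_i$. This contradicts
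\eqref{eq5} and proves the claim.

Corresponding graded pieces of $P$ and $P^\dagger$ are
$(\fl',M')$-modules of the same finite length. Hence
$P\simeq P^\dagger$. By \cite[Theorem 5.35]{KV}, $\Pi'_j(P)$ and
$\Gamma^j(P^\dagger)$ vanish for $j>s'$. By \cite[Theorem 3.5]{KV},
$\Pi'_j(P)\simeq\Gamma^{2s'-j}(P^\dagger)$, so $\Pi'_j(P)$ also vanishes
for $j<s'$. Thus only the terms with $a=0$ occur in the spectral
sequence of Proposition \ref{P52}, and Theorem \ref{T11}(ii) follows.
\end{proof}

\end{document}
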